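\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pk}{\mathbb{P}^k}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\hx}{\widehat{x}}
\newcommand{\hnu}{\widehat{\nu}}
\newcommand{\ua}{\underline{\alpha}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Crit}{Crit}
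\DeclareMathOperator{\CV}{CV}
\DeclareMathOperator{\PC}{PC}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Geometric pressure in several complex variables]{Geometric pressure for holomorphic endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry the theory of geometric pressure, known for rational maps and for multimodal maps of the interval, to several complex variables. Let $f$ be an arbitrary holomorphic endomorphism of $\Pk$ of degree $d\ge2$, and let $P(t)$ be the pressure of the singular potential $-t\log|\Jac f|$, taken over expanding measures. We prove that $P$ is real analytic on the whole interval around $0$ where the corresponding entropy exceeds $(k-1)\log d$. For each $t$ in this interval there is a unique equilibrium state. It is exponentially mixing and satisfies the Central Limit Theorem. Nothing is assumed about the critical orbits, and the threshold $(k-1)\log d$ cannot be lowered. For $k=1$ the interval is the one between the condensation and freezing points. The main tool is a Pesin theory which is uniform over all measures of large entropy.
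\end{abstract}

\maketitle
\tableofcontents

\section{Introduction. The main results}

The aim of this paper is to develop the thermodynamic formalism of geometric potentials in every complex dimension, with no hyperbolicity assumption. Our starting point is Theorem~A of Przytycki and Rivera-Letelier \cite{PR2}. It concerns transitive multimodal maps whose periodic orbits are all hyperbolic repelling. It says that the pressure of $-t\log|f'|$ is real analytic between the condensation and freezing points, and that the equilibrium states there are unique and have strong statistical properties. Its counterpart for a large class of rational maps is in \cite{PR1}.

Those proofs rest on three one-dimensional facts. Diffeomorphic pull-backs have bounded distortion. The critical set is finite, so one can try to enclose it in a small nice couple. The number of bad pull-backs grows at an arbitrarily small exponential rate. None of these is available for an endomorphism of $\Pk$ with $k\ge2$.

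We proceed in three stages.

\medskip

1. We find one family of inverse branches, with uniform size, contraction and distortion of the Jacobian, which is followed with definite probability by every measure of entropy above $(k-1)\log d+\eta$. This is Theorem~C.

\medskip

2. From these branches we build a nice inducing scheme. It captures all measures of almost maximal free energy, and it has exponential tails.

\medskip

3. We deduce the analyticity of the pressure, and the existence, uniqueness and statistical properties of equilibrium states. This is Theorem~A, our main result. Theorem~B is a version for more general potentials.

\medskip

For $k\ge2$, equilibrium states of H\"older potentials of small oscillation were constructed by Urba\'nski and Zdunik \cite{UZ}. They were studied by inducing in \cite{SUZ}. Bianchi and Dinh \cite{BD1,BD2} treated continuous potentials of oscillation less than $\log d$, and obtained a spectral gap for H\"older ones. These works impose a mild condition on $f$. They do not cover $-t\log|\Jac f|$, which is unbounded when the Julia set contains a critical point.

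The geometric pressure over expanding measures was considered by Bianchi and He \cite{BH}, who related its first zero to a notion of volume dimension. Limit theorems for $\log|\Jac f|$ with respect to the measure of maximal entropy are in \cite{Du1}. To our knowledge, for $k\ge 2$ and general $f$, neither the analyticity of $P$ nor the uniqueness of the equilibrium state was known for $t\ne0$.

The general strategy is to show that the orbits escaping a uniform part of the dynamics carry too little entropy. It goes back to Hofbauer, and in higher dimension to Buzzi \cite{Bu2}. Under the name of strong positive recurrence it was developed for surface diffeomorphisms in \cite{BCS,LY}, and for a class of entropy expanding maps in \cite{DL}.

\subsection{Expanding measures and geometric pressure}

Throughout, $f\colon\Pk\to\Pk$ is a holomorphic endomorphism of algebraic degree $d\ge2$, and $k\ge1$. Distances and norms refer to the Fubini--Study form $\omega$. We write
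$$
\psi:=\log|\Jac f|,\qquad h_*:=(k-1)\log d,
$$
where $\Jac f$ is the complex Jacobian. The function $\psi$ is bounded above, and equals $-\infty$ on the critical hypersurface $\Crit$. We denote by $\mu_0$ the measure of maximal entropy $k\log d$, and by $\sJ$ its support, the \emph{Julia set}.

\begin{defi}
An ergodic invariant probability measure $\nu$ is \emph{expanding} if all its Lyapunov exponents are positive. Let $\sM^+$ be the set of such measures. For $\nu\in\sM^+$ let $h_\nu$ be its entropy, and $\chi_\nu:=\int\psi\,d\nu$ the sum of its $k$ exponents. The \emph{geometric pressure} is
$$
P(t):=\sup\{h_\nu-t\chi_\nu:\nu\in\sM^+\}.
$$
A measure attaining the supremum is an \emph{equilibrium state}.
\end{defi}

This is the hyperbolic variational pressure of \cite{PRS,PR2}. Some restriction on the measures is needed, since a superattracting orbit has $\int\psi\,d\nu=-\infty$. We have $\mu_0\in\sM^+$ by \cite{BrD1}. Also $0<\chi_\nu\le\max\psi$ on $\sM^+$, so $P$ is finite and convex. Put $\chi_{\sup}:=\sup_{\sM^+}\chi_\nu$.

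Let $H(t)$ be the least value at $0$ of an affine function that lies below $P$ and touches it at $t$. Where $P$ is differentiable, $H(t)=P(t)-tP'(t)$. This is the entropy at inverse temperature $t$. We have $H(0)=k\log d$. By convexity, $H$ is non-decreasing on $(-\infty,0]$ and non-increasing on $[0,+\infty)$. Define
$$
t_-:=\inf\{t:H(t)>h_*\},\qquad t_+:=\sup\{t:H(t)>h_*\}.
$$
For $k=1$ we have $h_*=0$, and $t_-$, $t_+$ are the condensation and freezing points of \cite{PR1,PR2}.

\subsection{Statement of Theorem A: analyticity and equilibria}

\begin{theoA}
Let $f$ be a holomorphic endomorphism of $\Pk$ of degree $d\ge2$.
\begin{description}
\item[1. Analyticity] The function $P$ is real analytic on $(t_-,t_+)$. This interval contains $0$. More precisely,
$$
t_-\le-\frac{\log d}{\chi_{\sup}-\chi_{\mu_0}},\qquad
t_+\ge\frac{\log d}{\chi_{\mu_0}-h_*/2}>0,
$$
where the first bound is $-\infty$ if its denominator vanishes.
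\item[2. Equilibria] For each $t\in(t_-,t_+)$ there is a unique equilibrium state $\mu_t$. Its support is $\sJ$ and its entropy is $H(t)$. It has exponential decay of correlations for H\"older functions. It satisfies the Central Limit Theorem for H\"older functions and for $\log|\Jac f|$.
\item[3. Sharpness] For every $k$ there is an endomorphism for which $P$ is not analytic at $t_+$. There is another for which $P$ is not differentiable at $t_-$, and has there two equilibrium states, of entropies $k\log d$ and $h_*$.
\end{description}
\end{theoA}

In the Central Limit Theorem we allow zero variance.

\subsection{More general potentials}

Let $\cH$ be the vector space of functions $\varphi=u-t\psi$, with $u\colon\Pk\to\R$ H\"older continuous and $t\in\R$. For $\varphi\in\cH$ and $\nu\in\sM^+$ put
$$
\cF_\varphi(\nu):=h_\nu+\int\varphi\,d\nu,\qquad P(\varphi):=\sup_{\sM^+}\cF_\varphi .
$$
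The integrals $\int\varphi\,d\nu$ are bounded uniformly over $\sM^+$.

\begin{defi}\label{gap}
A potential $\varphi\in\cH$ has an \emph{entropy gap} if there is $\eta>0$ such that every $\nu\in\sM^+$ with $\cF_\varphi(\nu)\ge P(\varphi)-\eta$ satisfies $h_\nu\ge h_*+\eta$.
\end{defi}

\begin{theoB}
Suppose $\varphi\in\cH$ has an entropy gap.
\begin{enumerate}
\item For all $\varphi_1,\dots,\varphi_q\in\cH$, the function $s\mapsto P(\varphi+\sum_is_i\varphi_i)$ is real analytic near $0\in\R^q$.
\item There is a unique $\mu_\varphi\in\sM^+$ with $\cF_\varphi(\mu_\varphi)=P(\varphi)$. Its support is $\sJ$. It has exponential decay of correlations for H\"older functions, and satisfies the Central Limit Theorem for all functions in $\cH$.
\end{enumerate}
\end{theoB}

As in \cite{RS,BCS}, smoothness of the pressure makes uniqueness quantitative.

\begin{coro}\label{effective}
If $\varphi$ has an entropy gap and $\varphi_1\in\cH$, there is $C>0$ such that for every $\nu\in\sM^+$
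$$
\Big|\int\varphi_1\,d\nu-\int\varphi_1\,d\mu_\varphi\Big|\le C\sqrt{P(\varphi)-\cF_\varphi(\nu)} .
$$
In particular $|\chi_\nu-\chi_{\mu_0}|\le C\sqrt{k\log d-h_\nu}$ for every $\nu\in\sM^+$.
\end{coro}

\subsection{Uniform expansion for measures of large entropy}

A \emph{backward orbit} is a sequence $\hx=(x_0,x_1,\dots)$ with $f(x_{j+1})=x_j$. An invariant probability measure $\nu$ lifts to a unique shift-invariant measure $\hnu$ on the space of backward orbits, its natural extension.

A \emph{branch of order $n$} on a ball $B$ is a holomorphic map $g\colon B\to\Pk$ with $f^n\circ g=\mathrm{id}$. We write $|g|=n$. The maps $g_j:=f^{n-j}\circ g$, for $1\le j\le n$, are the \emph{truncations} of $g$. The image of a branch avoids $\Crit$. Two branches of the same order on $B$ either coincide or have disjoint images. Put
$$
\|g\|:=\max\{\Lip(g),\Lip(\psi\circ g)\}.
$$

\begin{defi}
For $K,\gamma>0$, let $G(K,\gamma)$ be the set of backward orbits $\hx$ with the following property. For every $j\ge1$ there is a branch $g_j$ of order $j$ on $B(x_0,1/K)$ with
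$$
g_j(x_0)=x_j\quad\text{and}\quad\|g_j\|\le Ke^{-2\gamma j}.
$$
\end{defi}

Pesin theory gives such constants for each expanding measure separately. We need them to be independent of the measure.

\begin{theoC}
For every $\eta>0$ there are $K,\gamma,c_0>0$ such that the following holds. Every finite union $Z$ of periodic orbits has an open neighbourhood $U_0$ such that, for each $\nu\in\sM^+$ with $h_\nu\ge h_*+\eta$,
$$
\hnu\,\{\hx\in G(K,\gamma):x_0\notin U_0\}\ge c_0 .
$$
\end{theoC}

The set $Z$ is there for the construction of nice sets. Notice that the orbits in $G(K,\gamma)$ are not required to approach $\Crit$ slowly.

\subsection{Complementary remarks}

\

1. A H\"older potential $u$ with $\max u-\min u<\log d$ has an entropy gap, because $P(u)\ge k\log d+\min u$. Ergodic measures of entropy larger than $h_*$ are expanding \cite{dT2,Du2}, so $P(u)$ is then the usual topological pressure. Thus Theorem~B applies, for every $f$, to the H\"older potentials of \cite{UZ,SUZ,BD1,BD2}.

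\smallskip

2. For $k=1$, Theorem~A gives the analyticity and the statistical properties of \cite{PR1}, without using nice couples. Our concern here is $k\ge2$.

\smallskip

3. We assert nothing outside $(t_-,t_+)$. For $k\ge2$ the pressure may remain analytic there, for instance for products of hyperbolic polynomials. We do not construct conformal measures for $f$, and we do not treat the tree and periodic pressures of \cite{PR2}.

\section{Preliminaries}

This section lists the known results that we use. The letter $C$ denotes positive constants which may change from line to line.

\subsection{Endomorphisms}

Put $\CV:=f(\Crit)$ and $\PC:=\bigcup_{n\ge1}f^n(\Crit)$. Each point has at most $d^k$ preimages, and there are finitely many periodic points of each period. A general reference is \cite{DS2}.

\begin{prop}\label{known}
\
\begin{enumerate}
\item If $x\notin\PC$, then $d^{-kn}\sum_{f^n(y)=x}\delta_y\to\mu_0$; see \cite{BrD2,DS2}.
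\item An ergodic invariant measure of entropy larger than $h_*$ gives no mass to hypersurfaces, hence none to $\PC$; see \cite{BrD2,DS2}. It is supported in $\sJ$; see \cite{dT1,Di}.
\end{enumerate}
\end{prop}

\subsection{Folding entropy}

Regard $x_0,x_1,\dots$ as random variables with law $\hnu$. The \emph{folding entropy} of $\nu$ is the conditional entropy $F_\nu:=H(x_1\mid x_0)$. Since $x_j$ determines $x_0,\dots,x_{j-1}$, the chain rule and stationarity give
\begin{equation}\label{chain}
H(x_1,\dots,x_n\mid x_0)=nF_\nu .
\end{equation}
For a $C^2$ self-map of a compact manifold, the entropy of an ergodic measure is at most its folding entropy minus the sum of its negative Lyapunov exponents \cite{LW}; see also \cite{Liu}. Together with Ruelle's inequality, this gives for $\nu\in\sM^+$
\begin{equation}\label{Ruelle}
h_\nu\le F_\nu,\qquad h_\nu\le2\chi_\nu .
\end{equation}

\subsection{Currents}

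Fix $r_0>0$ so small that balls of radius at most $4r_0$ are geodesically convex, and lie in affine charts where $\omega$ is uniformly comparable to the Euclidean form.

Let $S$ be a positive closed $(1,1)$-current on $\Pk$, with mass $M(S):=\int S\wedge\omega^{k-1}$. Since $(f^j)^*\omega^{k-1}$ is cohomologous to $d^{(k-1)j}\omega^{k-1}$,
\begin{equation}\label{push}
M(f^j_*S)=e^{jh_*}M(S).
\end{equation}
We use Lelong's monotonicity theorem \cite[Chapter III]{Dem} in two forms. For $s\le4r_0$,
\begin{equation}\label{LelongUp}
\int_{B(x,s)}S\wedge\omega^{k-1}\le Cs^{2k-2}M(S),
\end{equation}
and for every analytic hypersurface $Y$ of $B(x,s)$ passing through $x$,
\begin{equation}\label{LelongDown}
\int_{B(x,s)}[Y]\wedge\omega^{k-1}\ge C^{-1}s^{2k-2}.
\end{equation}
Here $C$ depends only on $k$.

\subsection{The full shift on a countable alphabet}

Let $\cA$ be finite or countable, and let $\sigma$ be the shift on $\Sigma:=\cA^{\mathbb N}$. A function $\Xi\colon\Sigma\to\R$ is \emph{H\"older} if its oscillation on cylinders of length $n\ge1$ is at most $C\theta^n$, for some $\theta<1$. It is \emph{summable} if $\sum_{\alpha\in\cA}\sup_{[\alpha]}e^\Xi<\infty$. Its pressure is
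$$
\sP(\Xi):=\lim_{n\to\infty}\frac1n\log\sum_{v\in\cA^n}\sup_{[v]}e^{S_n\Xi},
\qquad S_n\Xi:=\sum_{i<n}\Xi\circ\sigma^i .
$$

\begin{prop}[{\cite[Chapter 2]{MU}}]\label{shift}
Let $\Xi$ be H\"older.
\begin{enumerate}
\item The pressure $\sP(\Xi)$ is finite if and only if $\Xi$ is summable. It is the supremum of $h(m)+\int\Xi\,dm$ over ergodic $m$ using finitely many letters. It bounds this quantity for every invariant $m$ with $\Xi\in L^1(m)$.
\item If $\Xi$ is summable, there is a unique invariant \emph{Gibbs measure} $m_\Xi$. It is ergodic, and $m_\Xi[v]$ is uniformly comparable to $e^{S_n\Xi-n\sP(\Xi)}$ on each cylinder $[v]$ of length $n$. If $\Xi\in L^1(m_\Xi)$, then $m_\Xi$ is the only invariant $m$ with $\Xi\in L^1(m)$ and $h(m)+\int\Xi\,dm=\sP(\Xi)$.
\item Let $\Xi_1,\dots,\Xi_q$ be H\"older. If $\Xi+\sum s_i\Xi_i$ is summable for all $s$ near $0$, then its pressure is real analytic near $s=0$.
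\end{enumerate}
\end{prop}

For part (3) in several variables see also \cite[Section 6]{PR2}.

\begin{lemm}\label{strict}
If $\Xi$ is H\"older and summable, and $w$ is a finite word, then $\sP(\Xi-\one_{[w]})<\sP(\Xi)$.
\end{lemm}

\begin{proof}
Let $m$ be the Gibbs measure of $\Xi':=\Xi-\one_{[w]}$. By the Gibbs property and Jensen's inequality,
$$
\sum_{v\in\cA^n}\sup_{[v]}e^{S_n\Xi}\ge C^{-1}e^{n\sP(\Xi')}\int e^{S_n\one_{[w]}}\,dm\ge C^{-1}e^{n(\sP(\Xi')+m[w])}.
$$
Since $m[w]>0$, the lemma follows.
\end{proof}

\section{Uniform expansion. Proof of Theorem C}

We attach an energy to each inverse branch. Branches of large energy are few, for cohomological reasons. Branches of small energy can be continued, and have small distortion.

Counting inverse branches by their area and by the degree of the postcritical set is the method of Briend and Duval \cite{BrD2}. Iterated logarithms of quasi-plurisubharmonic functions belong to the complex Sobolev space of Dinh and Sibony \cite{DS1}; this is what will replace Koebe's theorem. Restarting the pull-back after each failure follows the count of bad pull-backs in \cite{PRS,PR2}.

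Fix $\eta>0$ and put
$$
\beta:=\eta/4,\qquad\gamma:=\beta/8,\qquad c_0:=\frac{\eta}{6\log(3d^k)} .
$$

\subsection{The energy of a branch}

Define the \emph{depth} $\ell:=1+\max\psi-\psi\ge1$. For every $\nu\in\sM^+$,
\begin{equation}\label{depth}
\int\ell\,d\nu\le1+\max\psi .
\end{equation}
Locally $\psi$ is the sum of a smooth function and the logarithm of the modulus of a holomorphic function. Hence $dd^c(-\ell)\ge-A\omega$ for some $A>0$. The function $y\mapsto-\log(-y)$ is convex and increasing on $(-\infty,-1]$, with derivative at most $1$. So $-\log\ell$ is quasi-plurisubharmonic, and
$$
S:=(A+1)\,\omega+[\CV]-dd^c\log\ell
$$
is a positive closed $(1,1)$-current on $\Pk$. It satisfies
\begin{equation}\label{dominate}
S\ge\omega+[\CV]+\frac{d\psi\wedge d^c\psi}{\ell^2}\qquad\text{on }\Pk\setminus\Crit .
\end{equation}

Given $r\in(0,r_0]$, put $r_j:=r(1+1/j)$ for $j\ge1$. Then $r<r_j\le2r$ and $r_j-r_{j+1}\ge r/(2j^2)$. The \emph{energy} of a branch $g$ of order $j$ on $B(x,r_j)$ is
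$$
E(g):=r^{2-2k}\int_{B(x,r_j)}g^*S\wedge\omega^{k-1}.
$$
We call $g$ \emph{heavy} if $E(g)>e^{-\beta j}$, and \emph{light} otherwise. It is essential that the constants in the next two lemmas do not depend on $r$.

\begin{lemm}\label{heavy}
There is $C_1>0$ such that, for all $x$, $r$ and $j$, the number of heavy branches of order $j$ on $B(x,r_j)$ is at most $C_1e^{(h_*+\beta)j}$.
\end{lemm}

\begin{proof}
Distinct branches have disjoint images, so $\sum_gg^*S\le f^j_*S$ on $B(x,r_j)$. By \eqref{LelongUp} and \eqref{push}, $\sum_gE(g)\le C_1e^{jh_*}$.
\end{proof}

Fix $\delta_0>0$ and finitely many charts, with uniformly bounded geometry, such that every set of diameter at most $\delta_0$ lies in one of them. We choose them so that in each chart
\begin{equation}\label{chart}
-\ell=\log|\vartheta|+b,
\end{equation}
where $\vartheta$ is holomorphic, $|\vartheta|\le1/e$, and $b$ and $\nabla b$ are bounded.

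\begin{lemm}\label{light}
There is $j_1$ such that the following holds for all $x$, $r$ and $j\ge j_1$. Let $g$ be a light branch of order $j$ on $B(x,r_j)$. Suppose that its image has diameter at most $\delta_0$, and that $\ell(g(x))\le e^{\gamma j}$. Put $B':=B(x,r_{j+1})$. Then
\begin{enumerate}
\item $\|g|_{B'}\|\le r^{-1}e^{-2\gamma j}$;
\item for each $y\in f^{-1}(g(x))$ there is a branch of order $j+1$ on $B'$ sending $x$ to $y$, and its image has diameter at most $\delta_0$.
\end{enumerate}
\end{lemm}

\begin{proof}
For $z\in B'$, the ball $B_z:=B(z,r/(2j^2))$ is contained in $B(x,r_j)$.

\partn{1} We work in a chart containing the image of $g$. There $\|Dg\|^2$ is comparable to a subharmonic function. The sub-mean value inequality on $B_z$ and \eqref{dominate} give
\begin{equation}\label{Dg}
r\|Dg(z)\|\le Cj^{2k}E(g)^{1/2}\le Cj^{2k}e^{-4\gamma j}\qquad(z\in B').
\end{equation}

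The function $\vartheta\circ g$ does not vanish. Let $L$ be its holomorphic logarithm with $|\operatorname{Im}L(x)|\le\pi$. Then $\operatorname{Re}L\le-1$. By \eqref{chart}, $|\operatorname{Re}L|$ is comparable to $\ell\circ g$. So $\log(-L)$ is holomorphic, and
$$
|\nabla\log(-L)|=\frac{|\nabla L|}{|L|}\le C\Big(\frac{|\nabla(\psi\circ g)|}{\ell\circ g}+\|Dg\|\Big).
$$
By \eqref{dominate}, the integral of the square of the right side over $B(x,r_j)$ is at most $Cr^{2k-2}E(g)$. The sub-mean value inequality now gives
$$
r|\nabla\log(-L)|\le Cj^{2k}e^{-4\gamma j}\qquad\text{on }B'.
$$
In particular $\log(-L)$ has bounded oscillation on $B'$. Hence
$$
|L|\le C|L(x)|\le C\ell(g(x))\le Ce^{\gamma j}\qquad\text{on }B'.
$$
Therefore $r|\nabla L|\le Cj^{2k}e^{-3\gamma j}$ on $B'$. By \eqref{chart} and \eqref{Dg}, the same bound holds for $r|\nabla(\psi\circ g)|$. As $B'$ is convex, part (1) follows for large $j$.

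\partn{2} Suppose $g(z)\in\CV$ for some $z\in B'$. Apply \eqref{LelongDown} to the hypersurface $g^{-1}(\CV)$ in $B_z$. This gives $E(g)\ge C^{-1}j^{4-4k}$, which is impossible for a light branch when $j$ is large.

So $g(B')$ avoids $\CV$. Over the complement of $\CV$ the map $f$ is a covering, and $B'$ is simply connected. Hence $g|_{B'}$ lifts through each $y\in f^{-1}(g(x))$.

The image of the lift is connected, and $f$ sends it onto a set of diameter at most $4e^{-2\gamma j}$, by part (1). Since $f$ has finite fibres and $\Pk$ is compact, the image has diameter at most $\delta_0$ once $j$ is large.
\end{proof}

\subsection{Proof of Theorem C}

\

\partn{Step 1. Choice of constants}
Choose $j_0\ge\max\{j_1,2\}$ so large that
\begin{equation}\label{j0}
\log(3C_1j^2)\le\beta j\ \text{ for all }j\ge j_0,\qquad\log3\le\beta j_0,
\end{equation}
and that $(1+\max\psi)\sum_{j\ge j_0}e^{-\gamma j}\le c_0/2$. Then choose $\Lambda$ with $(1+\max\psi)j_0/\Lambda\le c_0/2$.

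Let $\mathcal E$ be the set of backward orbits such that $\ell(x_j)>\Lambda$ for some $1\le j\le j_0$, or $\ell(x_j)>e^{\gamma j}$ for some $j\ge j_0$. By \eqref{depth} and Markov's inequality,
\begin{equation}\label{smallE}
\hnu(\mathcal E)\le c_0\qquad\text{for every }\nu\in\sM^+ .
\end{equation}

If $\hx\notin\mathcal E$, then $x_1,\dots,x_{j_0}$ lie in a fixed compact set disjoint from $\Crit$. So we can choose $r\le r_0$ with the following property. For every $\hx\notin\mathcal E$ and $j\le j_0$, there is a branch $g_j$ on $B(x_0,2r)$ sending $x_0$ to $x_j$. It satisfies $\|g_j\|\le r^{-1}e^{-2\gamma j}$, and its image has diameter at most $\delta_0$. Put $K:=1/r$.

\partn{Step 2. Orbits that meet no heavy branch}
Let $T(\hx)$ be the least $j\ge j_0$ such that some heavy branch of order $j$ on $B(x_0,r_j)$ sends $x_0$ to $x_j$. If there is no such $j$, put $T(\hx)=\infty$. We claim that
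\begin{equation}\label{good}
\{T=\infty\}\setminus\mathcal E\subset G(K,\gamma).
\end{equation}
Indeed, Step 1 takes care of the orders up to $j_0$. Suppose that $j\ge j_0$, that $g_j$ is defined on $B(x_0,r_j)$, and that its image has diameter at most $\delta_0$. It is light, because $T=\infty$. Lemma~\ref{light} gives the required bound for $g_j$ on $B(x_0,r)$. It also gives the same hypotheses for $g_{j+1}$. So \eqref{good} follows by induction.

\partn{Step 3. Orbits near $Z$}
Let $U$ be a union of small disjoint balls $U_z$ centred at the points $z\in Z$. We require that
\begin{itemize}
\item $f(U_z)$ meets no ball other than $U_{f(z)}$;
\item $f$ is injective on $U_z$ if $z\notin\Crit$;
\item $\ell>\Lambda$ on $U_z$ if $z\in\Crit$.
\end{itemize}
Since $f$ permutes $Z$, a point of $U$ has at most one preimage in $U\cap\{\ell\le\Lambda\}$. Put
$$
\mathcal R:=\{\hx\notin\mathcal E:x_0,\dots,x_{j_0}\in U\}.
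$$
On $\mathcal R$, the point $x_0$ determines $x_1,\dots,x_{j_0}$.

Take an integer $n_0\ge j_0/c_0$. Take an open neighbourhood $U_0$ of $Z$ with $f^i(U_0)\subset U$ for $0\le i\le n_0$. Let
$$
\mathcal E':=\{\hx:x_0\in U_0,\text{ and }x_j\notin U\text{ for some }j\le j_0\}.
$$
Suppose this event occurs at some time along a two-sided orbit. Then it cannot occur again between $j_0$ and $n_0$ steps later. So it occurs at most $j_0$ times among any $n_0$ consecutive times. Hence, for every invariant $\nu$,
\begin{equation}\label{smallE'}
\hnu(\mathcal E')\le j_0/n_0\le c_0 .
\end{equation}

\partn{Step 4. An entropy estimate}
Let $\nu\in\sM^+$ satisfy $h_\nu\ge h_*+\eta$. Fix an integer $J\ge j_0$, and put $\mathcal X_J:=\{T>J\}\setminus\mathcal R$. To each backward orbit we assign a first block $(x_1,\dots,x_j)$, a type and a weight.
\begin{itemize}
\item Type I, if $T\le J$. The block has length $j=T$ and weight
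$$
(3C_1j^2)^{-1}e^{-(h_*+\beta)j}.
$$
\item Type II, if $T>J$ and $\hx\in\mathcal R$. The block has length $j_0$ and weight $1/3$.
\item Type III, if $\hx\in\mathcal X_J$. The block has length $1$ and weight $1/(3d^k)$.
\end{itemize}
Given $x_0$, the weights of all possible pairs (type, block) add up to at most $1$. For type I this follows from Lemma~\ref{heavy}, and for type II from Step 3. By \eqref{j0}, a block of length $j$ and of type I or II has weight at least $e^{-(h_*+2\beta)j}$.

Apply the same rule to the shifted orbit starting at the end of the first block. Continue until the total length is at least $n$; it is then at most $n+J$. The resulting sequence of types and blocks determines $x_1,\dots,x_n$. Give it the product of the weights of its blocks.

No possible sequence is a proper initial segment of another. So, given $x_0$, their weights add up to at most $1$. Consequently the conditional entropy of the sequence is at most the expectation of minus the logarithm of its weight. The number of blocks of type III is at most the number of $i<n$ with $(x_i,x_{i+1},\dots)\in\mathcal X_J$. By \eqref{chain},
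$$
nF_\nu\le(n+J)(h_*+2\beta)+n\log(3d^k)\,\hnu(\mathcal X_J).
$$
Let $n\to\infty$ and then $J\to\infty$. Since $F_\nu\ge h_*+\eta$ by \eqref{Ruelle}, we obtain
$$
\hnu\big(\{T=\infty\}\setminus\mathcal R\big)\ge\frac{\eta-2\beta}{\log(3d^k)}=3c_0 .
$$

Remove $\mathcal E$ and $\mathcal E'$ from this set. By \eqref{smallE} and \eqref{smallE'}, what remains has measure at least $c_0$. It is contained in $G(K,\gamma)$ by \eqref{good}. Finally, an orbit outside $\mathcal R\cup\mathcal E\cup\mathcal E'$ has $x_0\notin U_0$. \qed

\section{Nice inducing schemes}\label{s:nice}

In this section $K\ge1/r_0$ and $\gamma>0$ are fixed, and $G:=G(K,\gamma)$. We also fix an integer $N$ with $e^{\gamma N}\ge\max\{K,20\}$.

We construct sets which are nice only with respect to a prescribed family of branches. The construction adapts those of \cite{R,Do}.

\subsection{Admissible branches and nice sets}

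\begin{defi}
A ball $B=B(a,\rho)$ is a \emph{base} if $4\rho\le1/K$ and the ball $B^*:=B(a,3\rho)$ satisfies $f^j(B^*)\cap B^*=\emptyset$ for $1\le j\le N$.

A branch $g$ on $B^*$ is \emph{admissible} if its truncations satisfy
$$
\|g_j\|\le K\ \text{ for }j\le N,\qquad\|g_j\|\le e^{-\gamma j}\ \text{ for }j>N.
$$
\end{defi}

Truncations of admissible branches are admissible. If $\hx\in G$ and $x_0\in B$, then all the branches along $\hx$ are defined on $B^*$ and are admissible.

Suppose $g$ is admissible and $g(B^*)$ meets $B^*$. Then $|g|>N$, and therefore
\begin{equation}\label{contract}
\Lip(g)\le e^{-\gamma|g|}\le1/20,\qquad\operatorname{diam}g(B^*)\le0.3\rho .
\end{equation}

Put $V_0:=B$. Let $V_{n+1}$ be the union of $B$ and of the sets $g(V_n)$, over all admissible $g$ such that $g(V_n)$ meets $B$. These open sets increase. By \eqref{contract} they lie in $B(a,1.3\rho)$. We call $V:=\bigcup_nV_n$ the \emph{nice set} of $B$.

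By construction, $g(V)\subset V$ for every admissible $g$ such that $g(V)$ meets $B$. Also, if $g$ is admissible and $g(V)$ meets $V$, then $g(B^*)\subset B(a,2\rho)$. So such branches can be composed.

\begin{lemm}\label{nice}
If $g$ is admissible and $g(V)\cap V\ne\emptyset$, then $g(V)\subset V$.
\end{lemm}

\begin{proof}
Every $z\in V$ is the image of a point of $B$ under a composition, possibly empty, of admissible branches $\xi$ such that $\xi(V)$ meets $B$. Let $e(z)$ be the least total order of such a composition.

Suppose $g(z')=z$ with $z,z'\in V$. We argue by induction on $e(z)+e(z')+|g|$. If $e(z)=0$, then $g(V)$ meets $B$ and we are done. Otherwise $z=\xi(y)$, where $\xi(V)$ meets $B$, $y\in V$ and $e(y)\le e(z)-|\xi|$.

If $|g|=|\xi|$, then $g=\xi$ and we are done.

If $|g|>|\xi|$, the truncation $g':=f^{|\xi|}\circ g$ sends $z'$ to $y$. By induction $g'(V)\subset V$. The branches $g$ and $\xi\circ g'$ agree at $z'$, so they coincide. Hence $g(V)\subset\xi(V)\subset V$.

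If $|g|<|\xi|$, the truncation $\xi':=f^{|g|}\circ\xi$ sends $y$ to $z'$. We have
$$
e(z')+e(y)+|\xi'|\le e(z')+e(z)-|g|.
$$
By induction $\xi'(V)\subset V$, and as before $\xi=g\circ\xi'$. Thus $g(V)$ contains $\xi(V)$, so it meets $B$. Hence $g(V)\subset V$.
\end{proof}

\subsection{The induced system}

A \emph{return} is an admissible branch $g$ with $g(V)\subset V$. Let $g$ and $\xi$ be returns such that $g(V)$ meets $\xi(V)$. If $|g|=|\xi|$, then $g=\xi$. If $|g|>|\xi|$, then $g':=f^{|\xi|}\circ g$ is a return by Lemma~\ref{nice}, and $g=\xi\circ g'$. In particular, the images of $V$ under returns are nested or disjoint.

\begin{defi}
A \emph{letter} is a return $\alpha$ such that $\alpha(V)$ is disjoint from $g(V)$ for every return $g$ of smaller order. Let $\cA$ be the set of letters. A \emph{word} is a finite composition of letters.
\end{defi}

Distinct letters send $V$ to disjoint sets. So a word determines its sequence of letters.

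Every return $g$ is a word. Indeed, let $\alpha$ be a return of least order such that $\alpha(V)$ meets $g(V)$. By the nesting property $\alpha$ is a letter. Either $g=\alpha$, or $g=\alpha\circ g'$ for a return $g'$ of smaller order.

By \eqref{contract}, the truncations of any word $v$ satisfy
\begin{equation}\label{words}
\|v_j\|\le K_1e^{-\gamma j},\qquad K_1:=Ke^{\gamma N}.
\end{equation}

Let $\Sigma:=\cA^{\mathbb N}$. For $\ua=(\alpha_0,\alpha_1,\dots)\in\Sigma$ put
$$
\tau(\ua):=|\alpha_0|,\qquad\pi(\ua):=\lim_{n\to\infty}\alpha_0\circ\dots\circ\alpha_n(a)\in\overline V .
$$
Then $\pi(\ua)=\alpha_0(\pi(\sigma\ua))$, so that $f^\tau\circ\pi=\pi\circ\sigma$. The \emph{induced potential} of $\varphi\in\cH$ is
$$
\Phi:=\sum_{j<\tau}\varphi\circ f^j\circ\pi .
$$

\begin{lemm}\label{Holder}
The function $\Phi$ is H\"older on $\Sigma$. Moreover $\sum_{j<\tau}|\varphi\circ f^j\circ\pi|\le C\tau$.
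\end{lemm}

\begin{proof}
On the cylinder $[\alpha]$ we have $\Phi(\ua)=\sum_{j=1}^{|\alpha|}\varphi\circ\alpha_j(\pi(\sigma\ua))$, where $\alpha_j$ now denotes the truncation of order $j$. By \eqref{words}, the functions $\sum_j\varphi\circ\alpha_j$ are H\"older on $B^*$, uniformly in $\alpha$. By \eqref{contract}, $\pi$ sends cylinders of length $n$ to sets of diameter at most $6\rho\cdot20^{-n}$. This proves the first assertion.

For the second it is enough to consider $\varphi=\psi$. Each term is at most $\max\psi$. Their sum is nonnegative, because letters are contractions. So the sum of their absolute values is at most $2\tau\max\psi$.
\end{proof}

\subsection{Projecting and lifting measures}

Let $\Delta:=\{(\ua,j):0\le j<\tau(\ua)\}$ be the tower over $\Sigma$, with its usual dynamics. The map $\Pi(\ua,j):=f^j(\pi(\ua))$ semiconjugates it to $f$.

Let $m$ be an ergodic $\sigma$-invariant probability measure with $\bar\tau_m:=\int\tau\,dm<\infty$. It determines an ergodic probability measure on $\Delta$, which gives mass $1/\bar\tau_m$ to the base level. Let $\nu_m$ be its image under $\Pi$. Two-sided sequences of letters determine backward orbits, and in this way the two-sided tower projects onto $\hnu_m$.

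Let $G_V$ be the set of backward orbits $\hx$ such that $x_0\in V$ and, for every $j\ge 1$, some admissible branch of order $j$ sends $x_0$ to $x_j$. Notice that
$$
G_V\supset\{\hx\in G:x_0\in B\}.
$$

\begin{lemm}\label{lift}
\
\begin{enumerate}
\item For $m$ as above, $\nu_m\in\sM^+$. For every $\varphi\in\cH$,
$$
h(m)+\int\Phi\,dm=\bar\tau_m\,\cF_\varphi(\nu_m).
$$
\item For $m$ as above, $\hnu_m(G_V)\le1/\bar\tau_m$.
\item Every $\nu\in\sM^+$ with $\hnu(G_V)>0$ is of the form $\nu_m$.
\end{enumerate}
\end{lemm}

\begin{proof}
\partn{1} Let $n$ be a time at which $(\ua,0)$ returns to the base level. By \eqref{contract}, $\|(Df^n)^{-1}\|\le e^{-\gamma n}$ at $\pi(\ua)$. So all exponents of $\nu_m$ are at least $\gamma$. By Lemma~\ref{Holder}, $\int\Phi\,dm=\bar\tau_m\int\varphi\,d\nu_m$.

By Abramov's formula, the measure on $\Delta$ has entropy $h(m)/\bar\tau_m$. Countable-to-one factor maps preserve entropy, see for example \cite{Bu1}. So it remains to check that $\Pi$ is countable-to-one on a set of full measure. We use the set of points that visit the base level with frequency $1/\bar\tau_m$.

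Suppose two sequences have the same image $x$ under $\pi$, and have a common return time $n$. Their initial words of order $n$ both send $f^n(x)$ to $x$, so they are equal. Hence two distinct sequences in $\pi^{-1}(x)$ have only finitely many common return times. Each set of return times has density $1/\bar\tau_m$, so there are at most $\bar\tau_m$ such sequences.

A point $(\ua,j)\in\Pi^{-1}(x)$ is determined by $\alpha_0$, by $j$, and by the sequence $\sigma\ua\in\pi^{-1}(f^{|\alpha_0|-j}(x))$. There are only countably many possibilities.

\partn{2} Consider a point of the two-sided tower at level $j\ge1$, with backward orbit $\hx$. Then $x_j=\pi(\ua)$ lies in the closure of $\alpha_0(V)$. Suppose $\hx\in G_V$, and let $g$ be the admissible branch of order $j$ sending $x_0$ to $x_j$. The open set $g(V)$ contains $x_j$, so it meets $\alpha_0(V)$. By Lemma~\ref{nice}, $g$ is a return. Since $j<|\alpha_0|$, this contradicts the definition of a letter. So only points of the base level can project into $G_V$.

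\partn{3} Almost every two-sided orbit $(y_n)_{n\in\mathbb Z}$ has the following property. The times $n$ with $(y_n,y_{n-1},\dots)\in G_V$ form a set which is unbounded in both directions.

Let $n<n'$ be consecutive such times. The admissible branch sending $y_{n'}$ to $y_n$ is a return, by Lemma~\ref{nice}. Write it as a word. Concatenating these words and recording the position of time $0$, we obtain a measurable equivariant map to the two-sided tower. Since letters are uniform contractions, its composition with $\Pi$ gives back $y_0$.

The image of $\hnu$ is therefore an ergodic probability measure on the tower which projects to $\nu$. Its normalized restriction to the base level gives $m$, and $\bar\tau_m<\infty$ by Kac's formula.
\end{proof}

Apply part (1) to the measures that use finitely many letters. By Proposition~\ref{shift}(1), for every $\varphi\in\cH$ and every base with $\cA\neq\emptyset$,
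\begin{equation}\label{nonpositive}
\sP(\Phi-P(\varphi)\tau)\le0 .
\end{equation}

\section{Analytic dependence on temperature. Equilibria}

Here we derive Theorems B and A from the following lemma, which is proved in Section~\ref{s:key}. The deduction through a two-variable pressure and a Young tower follows \cite{SU,PR1,PR2}.

\begin{lemm}[Key Lemma]\label{key}
Suppose $\varphi\in\cH$ has an entropy gap. Then there are $K$, $\gamma$, a base with nice set $V$, and constants $\delta,c>0$, such that:
\begin{enumerate}
\item every $\nu\in\sM^+$ with $\cF_\varphi(\nu)\ge P(\varphi)-\delta$ satisfies $\hnu(G_V)\ge c$;
\item $\displaystyle Z_n:=\sum_{\alpha\in\cA,\ |\alpha|=n}\ \sup_{[\alpha]}e^\Phi\le Ce^{n(P(\varphi)-\delta)}$ for all $n$;
\item the orders of the letters have greatest common divisor $1$;
\item for every open set $O$ meeting $\sJ$, some truncation of some word sends $B^*$ into $O$.
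\end{enumerate}
\end{lemm}

\subsection{Analyticity. Proof of Theorem B(1)}

Put $\varphi_s:=\varphi+\sum s_i\varphi_i$, and let $\Phi_s$ be its induced potential. We have $|\cF_{\varphi_s}-\cF_\varphi|\le C|s|$ on $\sM^+$. In particular $s\mapsto P(\varphi_s)$ is continuous.

Fix a small $s$, and take $\nu_n\in\sM^+$ with $\cF_{\varphi_s}(\nu_n)\to P(\varphi_s)$. For large $n$ we have $\cF_\varphi(\nu_n)\ge P(\varphi)-\delta$. By Lemma~\ref{key}(1) and Lemma~\ref{lift}, $\nu_n=\nu_{m_n}$ with $\bar\tau_{m_n}\le1/c$. Hence
$$
\sP(\Phi_s-P(\varphi_s)\tau)\ge\bar\tau_{m_n}\big(\cF_{\varphi_s}(\nu_n)-P(\varphi_s)\big)\longrightarrow0 .
$$
Together with \eqref{nonpositive}, this gives for all small $s$
\begin{equation}\label{zero}
\sP(\Phi_s-P(\varphi_s)\tau)=0 .
\end{equation}

By Lemma~\ref{Holder}, $|\Phi_s-\Phi|\le C|s|\tau$. So Lemma~\ref{key}(2) shows that $\Phi_s-p\tau$ is summable for $(s,p)$ near $(0,P(\varphi))$. By Proposition~\ref{shift}(3), its pressure is real analytic in $(s,p)$ there. Its derivative in $p$ is at most $-1$, because $\tau\ge1$. By \eqref{zero} and the Implicit Function Theorem, $s\mapsto P(\varphi_s)$ is real analytic near $0$. \qed

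\subsection{Equilibrium states. Proof of Theorem B(2)}

Let $m_\varphi$ be the Gibbs measure of $\Xi:=\Phi-P(\varphi)\tau$. By \eqref{zero}, the Gibbs property and Lemma~\ref{key}(2),
\begin{equation}\label{tail}
m_\varphi\{\tau=n\}\le Ce^{-\delta n}.
\end{equation}
In particular $\tau$ and $\Xi$ are $m_\varphi$-integrable. Put $\mu_\varphi:=\nu_{m_\varphi}$.

\partn{1. Existence and uniqueness}
By Proposition~\ref{shift}(2), $h(m_\varphi)+\int\Xi\,dm_\varphi=0$. By Lemma~\ref{lift}(1), $\mu_\varphi\in\sM^+$ and $\cF_\varphi(\mu_\varphi)=P(\varphi)$.

Let $\nu\in\sM^+$ be any measure with $\cF_\varphi(\nu)=P(\varphi)$. By Lemma~\ref{key}(1) and Lemma~\ref{lift}, $\nu=\nu_m$ for some $m$ with $h(m)+\int\Xi\,dm=0$. By Proposition~\ref{shift}(2), $m=m_\varphi$. Hence $\nu=\mu_\varphi$.

\partn{2. Support}
The entropy gap gives $h_{\mu_\varphi}>h_*$. So $\mu_\varphi$ is supported in $\sJ$, by Proposition~\ref{known}. The measure $m_\varphi$ charges every cylinder. By Lemma~\ref{key}(4), $\mu_\varphi$ charges every open set meeting $\sJ$.

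\partn{3. Statistical properties}
The tower $\Delta$, with reference measure $m_\varphi$, is a Young tower. It is aperiodic by Lemma~\ref{key}(3), and it has exponential tails by \eqref{tail}.

Suppose two sequences share their first $n\ge1$ letters. By \eqref{words} and \eqref{contract}, the corresponding points of any level have $\Pi$-images at distance at most $C20^{-n}$. So H\"older functions on $\Pk$ lift to H\"older functions on $\Delta$. Young's theorem \cite{Y} gives exponential decay of correlations.

Let $\varphi_1\in\cH$ have zero mean for $\mu_\varphi$. By Lemma~\ref{Holder} and \eqref{tail}, its induced potential is H\"older and square integrable. So it satisfies the Central Limit Theorem for $(\sigma,m_\varphi)$, see \cite{AD}. The sums of $|\varphi_1|$ along one excursion are at most $C\tau$, and $\tau\in L^2(m_\varphi)$. Hence the Central Limit Theorem passes to the tower \cite{MT}, and so to $(f,\mu_\varphi)$. \qed

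\begin{proof}[Proof of Corollary \ref{effective}]
The affine function $s\mapsto P(\varphi)+s\int\varphi_1\,d\mu_\varphi$ lies below $s\mapsto P(\varphi+s\varphi_1)$ and touches it at $0$. By Theorem~B there is $s_0>0$ such that, for $|s|\le s_0$ and $\nu\in\sM^+$,
$$
\cF_\varphi(\nu)+s\int\varphi_1\,d\nu\le P(\varphi+s\varphi_1)\le P(\varphi)+s\int\varphi_1\,d\mu_\varphi+Cs^2 .
$$
Put $\varepsilon:=P(\varphi)-\cF_\varphi(\nu)$. If $0<\varepsilon\le s_0^2$, take $s=\pm\sqrt\varepsilon$. If $\varepsilon=0$, then $\nu=\mu_\varphi$. If $\varepsilon>s_0^2$, use that the integrals of $\varphi_1$ are uniformly bounded. The last assertion is the case $\varphi=0$, $\varphi_1=\psi$.
\end{proof}

\subsection{Proof of Theorem A}

Let $t\in(t_-,t_+)$. By the monotonicity of $H$, we have $H(t)>h_*$. Take $\nu_n\in\sM^+$ with $h_{\nu_n}-t\chi_{\nu_n}\to P(t)$, and let $(h,\chi)$ be any limit point of $(h_{\nu_n},\chi_{\nu_n})$. The affine function $s\mapsto h-s\chi$ lies below $P$ and touches it at $t$. Hence $h\ge H(t)>h_*$. This shows that $-t\psi$ has an entropy gap.

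Theorem~B now gives the analyticity in part 1, and all of part 2. For the entropy, notice that $s\mapsto h_{\mu_t}-s\chi_{\mu_t}$ is the tangent line to $P$ at $t$, so $h_{\mu_t}=H(t)$.

The last argument also shows that $H(t)>h_*$ whenever $-t\psi$ has an entropy gap. We use this to bound $t_\pm$. For every $t$,
$$
P(t)\ge k\log d-t\chi_{\mu_0}.
$$
Suppose $h_\nu\le h_*+\eta$.

If $t\le0$, then $h_\nu-t\chi_\nu\le h_*+\eta+|t|\chi_{\sup}$. So there is an entropy gap when $|t|(\chi_{\sup}-\chi_{\mu_0})<\log d$.

If $0\le t\le2$, then \eqref{Ruelle} gives $h_\nu-t\chi_\nu\le(1-t/2)(h_*+\eta)$. So there is an entropy gap when $t(\chi_{\mu_0}-h_*/2)<\log d$. This condition already forces $t<2$, since $\chi_{\mu_0}\ge\frac k2\log d$ by \eqref{Ruelle}.

This completes parts 1 and 2. Part 3 is proved in Appendix~\ref{s:examples}. \qed

\section{Proof of Key Lemma}\label{s:key}

By Theorem~C, each measure of almost maximal free energy is captured by one of finitely many inducing schemes. The point is to show that a single scheme captures all of them.

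Let $\eta$ be given by Definition~\ref{gap}. Let $K,\gamma,c_0$ be given by Theorem~C for this $\eta$; its proof gives $K\ge1/r_0$. Let $G$ and $N$ be as in Section~\ref{s:nice}.

\subsection{Connecting two schemes}

Call a base $B$ \emph{essential} if $\hnu\{\hx\in G:x_0\in B\}>0$ for some $\nu\in\sM^+$ with $h_\nu>h_*$. By Proposition~\ref{known}(2) and Poincar\'e recurrence, there is then a backward orbit $\hx\in G$ such that
$$
x_0\in(B\cap\sJ)\setminus\PC,\qquad x_0\text{ is a limit point of }(x_n).
$$
We fix one such orbit for each essential base, and denote its branches on $B^*$ by $g_n$.

\begin{lemm}\label{prefix}
Let $B$ be essential. Let $D$ be a ball centred at $x_0$, and let $C_2>0$. There is $n$ such that $g_n(B^*)\subset D$ and the following holds. If $\xi$ is a branch on $D$ whose truncations satisfy $\|\xi_j\|\le C_2e^{-\gamma j}$, then $\xi\circ g_n$ is admissible.
\end{lemm}

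\begin{proof}
The diameter of $g_n(B^*)$ tends to $0$. So we can take $n>N$ with $g_n(B^*)\subset D$ and $C_2Ke^{-\gamma n}\le1$. The truncations of order at most $n$ are admissible. Those of order $n+j$ satisfy
$$
\|\xi_j\circ g_n\|\le C_2e^{-\gamma j}\cdot Ke^{-2\gamma n}\le e^{-\gamma(n+j)} .\qedhere
$$
\end{proof}

We will repeatedly use the following consequence of Proposition~\ref{known}(1). Let $x\notin\PC$, and let $O$ be an open set meeting $\sJ$. Then for every large $j$ there is a branch of order $j$, defined on a neighbourhood of $x$, with image in $O$. It sends $x$ to a point outside $\PC$. On a small enough ball around $x$, its truncations satisfy the hypothesis of Lemma~\ref{prefix} for some $C_2$.

\begin{lemm}\label{connect}
Let $B$ and $B'$ be essential bases, with nice sets $V$ and $V'$. There is a word $w$ in the alphabet $\cA'$ of $V'$ with the following property. For every ergodic $m$ on $(\cA')^{\mathbb N}$ with $\bar\tau_m<\infty$,
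$$
\hnu_m(G_V)\ge m[w]/\bar\tau_m .
$$
\end{lemm}

\begin{proof}
Primed symbols refer to $B'$. Take a branch $\xi$ on a small ball around $x_0$, with image in $B'$. Consider the branches $v\circ\xi$, where $v$ is any word in $\cA'$, possibly empty. By \eqref{words} they satisfy the hypothesis of Lemma~\ref{prefix} with a common constant. So there is $n$ such that
\begin{equation}\label{past}
v\circ\xi\circ g_n\ \text{ is admissible for }B,\ \text{ for every such }v .
\end{equation}

Next take a branch $\xi'$ on a small ball around $x_0'$, with image in $B$. Apply Lemma~\ref{prefix} to the base $B'$ and the single branch $\xi\circ g_n\circ\xi'$. We get $n'$ such that
$$
w:=\xi\circ g_n\circ\xi'\circ g'_{n'}
$$
is admissible for $B'$. Its image lies in $B'$. So $w$ is a return to $V'$, hence a word in $\cA'$.

Consider the points of the base level of the two-sided tower whose future starts with $w$. They form a set of measure $m[w]/\bar\tau_m$. Move this set forward by $|\xi|+n$ steps. Each resulting point projects into $\xi'\circ g'_{n'}(\overline{V'})\subset B$. Its backward orbit follows $\xi\circ g_n$, and then letters of $\cA'$. By \eqref{past} this backward orbit is in $G_V$.
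\end{proof}

\subsection{End of the proof}

\

\partn{Part 1}
Let $Z$ be the set of periodic points of period at most $N$, and let $U_0$ be given by Theorem~C. Every point outside $U_0$ is the centre of a base. By compactness, finitely many bases $B_1,\dots,B_q$ cover $\Pk\setminus U_0$.

Let $\nu\in\sM^+$ satisfy $\cF_\varphi(\nu)\ge P(\varphi)-\eta$. Then $h_\nu\ge h_*+\eta$. By Theorem~C, for some $i$
\begin{equation}\label{somei}
\hnu\,\{\hx\in G:x_0\in B_i\}\ge c_0/q .
\end{equation}
This base $B_i$ is essential. In particular essential bases exist. Fix one, $B$, and let $V$ be its nice set.

For each essential $B_i$, let $w_i$ be the word given by Lemma~\ref{connect} with $B'=B_i$. Let $\Xi_i$ be the function $\Phi-P(\varphi)\tau$ for the scheme of $B_i$. By \eqref{nonpositive}, $\sP(\Xi_i)\le0$, so $\Xi_i$ is summable. By Lemma~\ref{strict} there is $\kappa>0$ such that
$$
\sP(\Xi_i-\one_{[w_i]})\le-\kappa\qquad\text{for every essential }B_i .
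$$
Put $\delta:=\min\{\eta,\ \kappa c_0/(2q)\}$.

Suppose now that $\cF_\varphi(\nu)\ge P(\varphi)-\delta$, and let $i$ be as in \eqref{somei}. By Lemma~\ref{lift}, $\nu=\nu_m$ for a measure $m$ in the scheme of $B_i$, with $\bar\tau_m\le q/c_0$. By Proposition~\ref{shift}(1) and Lemma~\ref{lift}(1),
$$
-\kappa\ge\bar\tau_m\big(\cF_\varphi(\nu)-P(\varphi)\big)-m[w_i]\ge-\frac\kappa2-m[w_i].
$$
So $m[w_i]\ge\kappa/2$. By Lemma~\ref{connect}, $\hnu(G_V)\ge c:=\kappa c_0/(2q)$.

\partn{Part 2}
From now on we work in the scheme of $B$. There are at most $d^{kn}$ letters of order $n$, so each $Z_n$ is finite. Let $n>1/c$ and $Z_n>0$.

Let $m$ be the Bernoulli measure on the letters of order $n$, with weights proportional to $\sup_{[\alpha]}e^\Phi$. The oscillation of $\Phi$ on cylinders of length one is bounded. So, by Lemma~\ref{lift}(1),
$$
n\,\cF_\varphi(\nu_m)=h(m)+\int\Phi\,dm\ge\log Z_n-C .
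$$
On the other hand, Lemma~\ref{lift}(2) gives $\hnu_m(G_V)\le1/n<c$. By Part 1, $\cF_\varphi(\nu_m)<P(\varphi)-\delta$. This is the required bound.

\partn{Part 3}
Take two branches of consecutive orders, defined on a small ball around $x_0$, with images in $B$. Lemma~\ref{prefix} applies to both with the same $n$. It produces two returns of consecutive orders. Since returns are words, the orders of the letters have greatest common divisor $1$.

\partn{Part 4}
Take a branch $\xi$ near $x_0$ with image in $O$. Take a branch $\xi'$ near $\xi(x_0)$ with image in $B$. By Lemma~\ref{prefix}, $\xi'\circ\xi\circ g_n$ is a return for a suitable $n$. Its truncation $\xi\circ g_n$ sends $B^*$ into $O$. \qed

\appendix
\section{The threshold is sharp}\label{s:examples}

We prove part 3 of Theorem~A. Let $p(z)=z^2+c$. The polynomial map
$$
f(z_1,\dots,z_k)=(p(z_1),z_2^2,\dots,z_k^2)
$$
extends to an endomorphism of $\Pk$ of degree $2$.

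The hyperplane at infinity is critical. So expanding measures live on the set of bounded orbits in $\C^k$. Their exponents are those of the coordinate maps. Hence they are supported on $J(p)\times\mathbb T^{k-1}$, where $J(p)$ is the Julia set of $p$ and $\mathbb T$ is the unit circle. On this set $\psi$ is cohomologous to $\log|p'(z_1)|+h_*$.

The entropy of an invariant measure on this set is at most $h_*$ plus the entropy of its first marginal. Equality holds for the product of this marginal with Haar measure, which is ergodic if the marginal is. Therefore
$$
P(t)=P_p(t)+(1-t)h_*,\qquad H(t)=H_p(t)+h_*,
$$
where $P_p$ and $H_p$ are the corresponding functions for $p$.

\partn{1} Let $c=1/4$, and let $t_0$ be the Hausdorff dimension of $J(p)$. Then $P_p$ is positive for $t<t_0$ and vanishes for $t\ge t_0$; see \cite{DU,PRS}. So $H_p$ is positive on $[0,t_0)$ and zero on $[t_0,+\infty)$. Hence $t_+=t_0$, and $P$ is not analytic at $t_+$.

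\partn{2} Let $c=-2$. Then $P_p(t)=\max\{(1-t)\log2,\,-t\log4\}$; see \cite{MS}. So $t_-=-1$, and $P$ is not differentiable there. At $t=-1$ both $\mu_0$ and the product of the Dirac mass at $z_1=2$ with Haar measure are equilibrium states. Their entropies are $k\log2$ and $h_*$. \qed

\end{document}
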